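\documentclass[10pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bR}{\mathbb R}\newcommand{\bE}{\mathbb E}
\newcommand{\bL}{\mathbb L}\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}\newcommand{\fA}{\mathfrak A}\newcommand{\fK}{\mathbf K}
\newcommand{\ri}{\mathrm i}\newcommand{\rd}{\mathrm d}\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Mass generation in the lattice Gross--Neveu model\\ with any number $N\geq2$ of flavors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
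We prove that a two-dimensional lattice Gross--Neveu model without bare mass generates a mass for every number $N\geq2$ of Dirac flavors, at arbitrarily weak coupling. In every ground state all charged excitations, including the fermions, lie above a spectral gap. The discrete chiral symmetry is spontaneously broken and the condensate is non-zero. Equivalently, the self-dual Ashkin--Teller model with $2N\geq4$ colors has a first-order transition at arbitrarily small four-spin coupling. Earlier proofs for Gross--Neveu models required $N$ to be large.

The proof does not follow the renormalization group flow. We bound the large-scale fluctuations of a height function by a variational constant, and show that the interaction pushes this constant below its free value. We then show that the non-abelian flavor symmetry forces any constant below the free value to be zero.
\end{abstract}

\tableofcontents

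\section{Introduction}

In an asymptotically free field theory the effective coupling grows with the distance. Gross and Neveu~\cite{GN} argued that, for $N$ flavors of massless fermions with interaction $(\bar\psi\psi)^2$ in two dimensions, this growth ends with the breaking of the discrete chiral symmetry and the appearance of a fermion mass. The one-loop beta function is proportional to $N-1$, so this should happen for all $N\geq2$, however small the bare coupling is.

Constructive methods control the theory as long as the effective coupling is small. For example, Duch~\cite{Du} solves the Polchinski equation for all $N\geq2$, with a mass term in the action that stops the flow. Without such a term the flow leaves the perturbative region, and so far only the small parameter $1/N$ has given access to what happens next. In this paper we treat the infrared problem for all $N\geq2$, in a lattice regularization that keeps the flavor and chiral symmetries exact.

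\subsection{Main results}

Let $\fA$ be the $*$-algebra of polynomials in fermionic annihilation and creation operators $\psi^i_j,\psi^{i*}_j$, with flavors $i\in\{1,\ldots,N\}$ and sites $j\in\bZ+\frac12$. We write $\rho^i_j:=\psi^{i*}_j\psi^i_j$ and $Q_i:=\sum_j\rho^i_j$, and denote by $\tau$ the shift by one site. For $x\in\bZ$ set
\[
K^i_x:=\psi^{i*}_{x-1/2}\psi^i_{x+1/2}+\psi^{i*}_{x+1/2}\psi^i_{x-1/2},\qquad K_x:=\textstyle\sum_iK^i_x .
\]
For $\delta\in(0,\pi/4)$ we call a probability measure $\nu$ on $[\pi/4-\delta,\pi/4+\delta]$ \emph{$\delta$-admissible} if it is symmetric about $\pi/4$ and its variance $g$ is positive. The model is built from the positive invertible operators
\begin{equation}\label{eq:gate}
R_x:=\int(\cos\theta)^N e^{J(\theta)K_x}\,\nu(\rd\theta),\qquad \sinh J(\theta)=\tan\theta,
\end{equation}
which we call gates. Let $R_{\rm e}$ and $R_{\rm o}$ be the products of the gates over even and over odd $x$. We set
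\[
B:=R_{\rm e}^{1/2}R_{\rm o}^{1/2},\qquad T:=B^*B,\qquad
\beta(O):=TOT^{-1},\qquad \gamma(O):=B^{-1}\tau(O)B .
\]
The products are formal, but $\beta$ and $\gamma$ are well-defined automorphisms of the algebra $\fA$. The operator $T$ is the transfer matrix, $\beta$ is a step in Euclidean time and $\gamma$ is the discrete chiral transformation.

For even $n$ let $T_n$ be the transfer matrix of the chain of sites in $(0,n)$, with gates $R_1,\ldots,R_{n-1}$. A bare mass $m$ is introduced by replacing $R_x$ with $R_xe^{(-1)^xmK_x}$. We denote the resulting transfer matrix by $T_n(m)$ and the pressure by $p(m):=\lim_n(2n)^{-1}\log\|T_n(m)\|$. The pressure is even in $m$.

\begin{dfn}\label{dfn:gs}
A \emph{ground state} is a $\tau^2$-invariant state $\omega$ on $\fA$ such that $0\leq\omega(O^*\beta(O))\leq\omega(O^*O)$ for all $O\in\fA$. The compact convex set of ground states is denoted by $\cG$.
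\end{dfn}

\begin{thm}\label{thm:main}
Let $N\in\{2,3,\ldots\}$. There exists $\delta>0$ such that the following statements hold for every $\delta$-admissible $\nu$.
\begin{itemize}
\item[(A)] There exists $M>0$ with the following property. If $O\in\fA$ satisfies $[Q_i,O]=q_iO$ for all $i$ and $(q_1,\ldots,q_N)\neq0$, then
\[
|\omega(O'\beta^k(O))|\leq e^{-Mk}\,\|O'\|\,\|O\|\qquad\text{for all }\omega\in\cG,\ O'\in\fA,\ k\geq0 .
\]
In particular, this bound holds for the fermion field $O=\psi^i_j$.
\item[(B)] There exists $\omega\in\cG$ such that $\omega\circ\gamma$ is a ground state different from $\omega$.
\item[(C)] The chiral condensate $\lim_{m\searrow0}(p(m)-p(0))/m$ is strictly positive.
\end{itemize}
\end{thm}
\begin{proof}
The three items are Theorems~\ref{thm:gap},~\ref{thm:ssb} and~\ref{thm:condensate}.
\end{proof}

\begin{rem}
The Grassmann kernel of $R_x$ is $\int(\cos\theta)^N\exp(\sum_i\bar\psi^i\cdot e^{J(\theta)\sigma_1}\psi^i)\,\nu(\rd\theta)$, where $\sigma_1,\sigma_2,\sigma_3$ denote the Pauli matrices. For $\theta=\pi/4$ one obtains $N$ massless Dirac fermions, and a staggered shift of $\theta$ gives them a mass. Thus $\theta-\pi/4$ is the auxiliary field of~\cite{GN} and $g$ is the bare coupling. Infinite volume limits of the Berezin integrals on tori are ground states, since for such limits the sequence $\omega(O^*\beta^k(O))$, $k\geq0$, is non-negative, bounded and log-convex.
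\end{rem}

\begin{rem}\label{rem:AT}
The same transfer matrix describes $2N$ Ising models on the square lattice with the bond weight $\int\prod_{a=1}^{2N}(1+s^a_zs^a_{z'}\sin\theta)^{1/2}\,\nu(\rd\theta)$; see Sec.~\ref{sec:final}. This is a self-dual $2N$-color Ashkin--Teller model with four-spin coupling of order $g$. Item~(C) states that its transition has a latent heat.
\end{rem}

\begin{rem}
For $N=1$ the model is a critical six-vertex model, so the assumption $N\geq2$ is necessary. The mass $M$ must tend to zero with $\delta$, because the ground states converge to the massless Fermi sea. We do not prove a quantitative lower bound on $M$ or a gap in the flavor singlet sector, and we do not construct the continuum limit.
\end{rem}

\subsection{Method of the proof}

Our guide is a principle of conformal field theory~\cite{Af}: the level of a non-abelian current algebra is an integer, so a level that has dropped below one must be zero. We replace the level by a constant $\kappa$, defined on the lattice by a variational problem. The problem is modeled on the Drude weight~\cite{Ko} and on the correctors of homogenization theory~\cite{KV}. The constant $\kappa$ enters a Gaussian domination bound in the sense of~\cite{FSS}. We prove that $\kappa<2/\pi$ implies $\kappa=0$, where $2/\pi$ is the value for free fermions. This implication does not use the smallness of the coupling.

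\subsection{Possible generalizations}

Items~(A) and~(B) hold for every admissible $\nu$ with $\kappa<2/\pi$. We expect that this inequality is always true, but we prove it only for small $\delta$. The argument should also apply to an odd number of colors greater than four, and to the spin sector of other reflection positive models with $SU(2)$ symmetry.

\subsection{Overview of the literature}

The Gross--Neveu model with a bare mass was constructed in~\cite{GK,FMRS,DR,Du}, and the massless model in finite volume was studied in~\cite{DY}. The closest earlier results are those of Kopper, Magnen and Rivasseau~\cite{KMR} and of Fabbri and Goller~\cite{FG}. The first work proves symmetry breaking and exponential decay of the fermion two-point function with a fixed ultraviolet cutoff. The second proves chiral long-range order in three lattice regularizations, which differ from ours. Both assume that $N$ is large.

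By formal bosonization the model with $N=2$ corresponds to two sine-Gordon models at the marginal point~\cite{Wi}. Bhattacharya~\cite{Bh} recently constructed the marginal sine-Gordon model with a mass gap. For the bosonic $O(n)$ models, exponential decay at all temperatures was obtained in~\cite{OAa}.

The first-order transition of the Ashkin--Teller model with more than two colors was predicted in~\cite{GW,Fr,Sh}. The limit of infinite coupling is a Potts model, for which the discontinuity was proved in~\cite{DGHMT}. The sources of the other ideas we use are named where they appear.

\section{Strategy of the proof}

The occupation numbers of each flavor define a height function $h^i$ on the plane. We study the integer-valued function $u=(h^1-h^2)/2$. Its gradient is one component of the current of the group $SU(2)$ acting on the first two flavors. For free fermions $u$ behaves at large scales as a Gaussian field with covariance $\frac2\pi(-\Delta)^{-1}$. In the interacting model its fluctuations are bounded by those of the field with covariance $\kappa(-\Delta)^{-1}$. A first-order computation gives $\kappa\leq2/\pi-4g/\pi^2+o(g)$.

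Reflection positivity implies that suitable scaling limits of $u$ are Gaussian with covariance $\fK(-\Delta)^{-1}$, for a random constant $\fK\leq\kappa$. Let $\bar u_0$ and $\bar u_r$ be local averages of $u$ at distance $r$, and consider the expectation of $\sin(\pi\bar u_0)\sin(\pi\bar u_r)$. If $\fK>0$, the Gaussian law shows that it is at least of order $r^{-\pi\kappa/2}$. However, $\sin(\pi\bar u_0)$ is a sum of charged operators, and the correlations of such operators are at most of order $r^{-2/(\pi\kappa)}$. These estimates are incompatible when $\kappa<2/\pi$. Hence $\fK=0$, and the same comparison shows that local averages of $u$ are close to integers.

We then use a smoothly rounded local average of $u$ as a trial function and obtain $\kappa=0$. This gives a Peierls bound for the level lines of $u$, from which the theorem follows.

Secs.~\ref{sec:transfer}--\ref{sec:sym} contain the tools. In Secs.~\ref{sec:gd} and~\ref{sec:weak} we define $\kappa$ and prove that $\kappa<2/\pi$. In Secs.~\ref{sec:limit} and~\ref{sec:zero} we prove that $\kappa=0$. The consequences are derived in Secs.~\ref{sec:loops} and~\ref{sec:final}. Constants denoted by $C$ may depend on $N$ and $\nu$.

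\section{Transfer matrix and ground states}\label{sec:transfer}

In this section we relate ground states to norms of transfer matrices of finite chains.

An element of $\fA$ is \emph{neutral} if it commutes with all $Q_i$. We write $\re O:=(O+O^*)/2$ and $Q:=Q_1-Q_2$. For an even polynomial $X\in\fA$ we denote by $X_n$ the sum of those $\tau^xX$, $x\in2\bZ$, that are supported in $(2,n-2)$.

Let $\omega\in\cG$ and let $\Omega$ be the cyclic vector of its GNS representation. By Def.~\ref{dfn:gs} the formula $\hat TO\Omega:=\beta(O)\Omega$ defines an operator with $0\leq\hat T\leq1$ and $\hat T\Omega=\Omega$. In particular, $\omega\circ\beta=\omega$.

\begin{lem}\label{lem:compare}
If $\omega\in\cG$ and $O\in\fA$ is supported in $(2,n-2)$, then $\|O\Omega\|\leq C\|OT_n\|/\|T_n\|$.
\end{lem}
\begin{proof}
The even element $G:=R_{\rm o}^{1/2}R_0R_nR_{\rm o}^{-1/2}$ is supported within distance $2$ of $\{0,n\}$, and $\|G^{\pm1}\|\leq C$. On the matrix algebra of the sites in $(0,n)$ the map $\beta$ is conjugation by $GT_n$. Hence $Y:=T_n^{-1}G^{-1}\hat T$ commutes with this matrix algebra. It follows that $\|T_n\|\|Y\|=\|T_nY\|\leq C$. Finally, $O\Omega=O\hat T\Omega=GOT_nY\Omega$.
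\end{proof}

\begin{lem}\label{lem:norm}
Let $X\in\fA$ be even and self-adjoint. Both $\log\|e^{\ep X_n/2}T_ne^{\ep X_n/2}\|$ and $\log\|e^{\ep X_n}T_n\|$ are bounded by
\[
\log\|T_n\|+\tfrac{\ep n}2\big(\max_{\omega\in\cG}\omega(X)+o(1)\big),
\]
where $o(1)$ refers to the limit $n\to\infty$ followed by $\ep\searrow0$. The same holds for the transfer matrices $BB^*$ and $e^{\lambda Q}T$, $\lambda\in\bR$, with their own ground states.
\end{lem}
\begin{proof}
Let $T':=e^{\ep X_n/2}T_ne^{\ep X_n/2}$ and let $\omega'$ be the state given by a top eigenvector of $T'$. For almost every $\ep$ we have $\partial_\ep\log\|T'\|=\omega'(X_n)$. Moreover, $0\leq\omega'(O^*T'OT'^{-1})\leq\omega'(O^*O)$. For translates of a fixed $O$ away from the ends of the chain, $T'OT'^{-1}=\beta(O)+O(\ep)$ uniformly in $n$. So every limit point, as $n\to\infty$ and $\ep\to0$, of the average of $\omega'$ over even translations is a ground state. Integration in $\ep$ gives the first bound. The second follows from $\|e^{\ep X_n}T_n\|^2\leq\|e^{\ep X_n}T_ne^{\ep X_n}\|\|T_n\|$.
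\end{proof}

\section{Height representation}\label{sec:height}

In this section we write the model as a classical system and show that all of its equilibrium states are reflection positive in four directions.

\begin{dfn}
A point $(x,t)\in\bZ^2$ is a \emph{face} if $x+t$ is even and a \emph{vertex} otherwise. The \emph{edges} join vertices at distance $\sqrt2$ and are identified with their midpoints. A configuration assigns numbers $\rho^i_e\in\{0,1\}$ to the edges so that, for each flavor and each vertex, the two lower edges have the same sum as the two upper edges.

The height $h^i$ is defined on the faces up to a constant. It increases by $2\rho^i_e-1$ when $e$ is crossed from left to right. We set $q_e:=\rho^1_e-\rho^2_e$ and $u:=(h^1-h^2)/2$, which we take to be integer-valued. The weight of a vertex is $\int(\sin\theta)^a(\cos\theta)^b\,\nu(\rd\theta)$. Here $a$ counts the flavors whose heights above and below the vertex differ, and $b$ counts those whose heights to its left and right differ.
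\end{dfn}

The vertex weights are the matrix elements of the gate in the occupation number basis. Since $\nu$ is symmetric, they are invariant under all isometries of the lattice of faces, acting on the heights.

An \emph{equilibrium state} is a periodic probability measure on configurations that maximizes the sum of the entropy and the mean logarithm of the weight per unit area. We use the variational principle~\cite{Ru} in the following form. For the model and for each of its periodic local perturbations, this maximum equals the pressure with free boundary conditions. The right derivative of the pressure in the direction of a perturbation is the maximum, over equilibrium states, of the mean of the perturbation per unit area.

The first part of the next proof adapts an argument of Vafa and Witten~\cite{VW}.

\begin{lem}\label{lem:rp}
Every equilibrium state $\mu$ is invariant under translations by $2\bZ^2$. It is invariant and reflection positive with respect to each of the lines $t=k$, $x=k$ and $x\pm t=2k$, where $k\in\bZ$.
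\end{lem}
\begin{proof}
Let $\Theta$ be the reflection in $t=k$. A real local function $X$ is a sum of products of diagonal operators acting at various times. Since the gates are invertible, we can move all of them between the two square roots of the layer of gates at time $k$. This represents $X$ by a local operator $O_X$, and $O_{\Theta X}=O_X^*$.

Take $X=F-\Theta F$ with $F$ local, or $X=-F\,\Theta F$ with $F$ local and supported in $t>k$. Then $O_X$ is anti-self-adjoint or non-positive. In both cases $\|1+\ep O_X\|\leq1+C\ep^2$ for small $\ep>0$.

Multiply the weight by the translates of $1+\ep X$ along a sparse lattice of periods of $\mu$. Free boundary conditions on the sides of a box can be imposed by one-site gates that are positive definite and have positive entries. Bounding the partition function by a product of operator norms, we see that the pressure increases by at most $C\ep^2$. Hence $\mu(\log(1+\ep X))\leq C\ep^2$ and $\mu(X)\leq0$. This proves the claims for $t=k$, and by symmetry for $x=k$. These reflections generate the translations by $2\bZ^2$.

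Now fix an even $k>0$ and restrict $\mu$ to the strip $0\leq x+t\leq2k$. Tile the plane with copies of this restriction and of its mirror image, in alternation. Join them as a Markov chain, so that neighboring strips are conditionally independent given the edges on their common boundary. The resulting periodic measure $\mu'$ is invariant and reflection positive with respect to $x+t=0$.

The mean logarithmic weights of $\mu'$ and $\mu$ agree. Each strip contributes to the entropy of $\mu'$ its $\mu$-entropy conditional on one boundary line. This is at least its $\mu$-entropy conditional on the whole adjacent half-plane. So $\mu'$ is an equilibrium state, and by the first part it is $2\bZ^2$-invariant. Therefore $\mu'$ and $\mu$ agree on every local function with a translate inside the strip. Letting $k\to\infty$ proves the claims for $x+t=0$. The other diagonal lines follow by symmetry.
\end{proof}

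\begin{dfn}
Let $\Delta$ be a rectangle with corners in $2\bZ^2$. Cut its edges into halves. An \emph{insertion} in $\Delta$ is a real function of the occupation numbers of these half-edges, which replaces the constraint that the two halves of each edge agree. Functions of the configuration in $\Delta$ are special insertions. Tile a square torus by $k$ successive reflections of $\Delta$ and put the corresponding reflection of an insertion $X$ in each tile. We define $\|X\|_\Delta$ as the upper limit of the $k$-th root of the normalized partition function, along tori whose sides are factorials.
\end{dfn}

The gates are positive definite, so the torus is reflection positive with respect to the sides of the tiles. We use the chessboard estimate~\cite{FILS}. It bounds the normalized partition function with arbitrary insertions in the tiles by the product of the corresponding $k$-th roots, and implies that $\|\cdot\|_\Delta$ is a seminorm. Repeated subdivision into four squares gives
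\begin{equation}\label{eq:multi}
\Big\|\prod_\square X_\square\Big\|_\Delta\leq\prod_\square\|X_\square\|_\square
\end{equation}
for insertions in disjoint dyadic subsquares $\square$ of a square $\Delta$.

Every equilibrium state satisfies, for non-negative functions $X$,
\begin{equation}\label{eq:BK}
\mu(X)\leq\|X\|_\Delta ;
\end{equation}
compare~\cite{BK}. To see this, fix the boundary edges of a large box and reflect the box twice to form a torus. This shows that the free and periodic pressures agree when the weight is multiplied by all reflections of $1+\ep X$. The variational principle and Lemma~\ref{lem:rp} give $\mu(\log(1+\ep X))\leq\log\|1+\ep X\|_\Delta\leq\ep\|X\|_\Delta$, and we let $\ep\searrow0$.

Let $\bL$ be one of the square lattices $2\bZ^2$ and $(1,1)+2\bZ^2$. Each vertex is the midpoint of one bond $b$ of $\bL$, and its half-edges determine the increment $\rd u(b)$. For a finitely supported real function $\xi$ on the bonds we write $(\xi,\rd u):=\sum_b\xi(b)\rd u(b)$ and $\|\xi\|^2:=\sum_b\xi(b)^2$.

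\begin{lem}\label{lem:crude}
Let $\xi$ be supported on bonds with midpoints inside $\Delta$. Let $I$ be a product of at most two single-edge insertions bounded by one. Then $\|Ie^{(\xi,\rd u)}\|_\Delta\leq Ce^{C\|\xi\|^2}$. Moreover, $\mu(e^{(\xi,\rd u)})\leq e^{C\|\xi\|^2}$ for every equilibrium state $\mu$.
\end{lem}
\begin{proof}
We may assume that $I\geq0$. By the Cauchy--Schwarz inequality and symmetry it suffices to consider vertical bonds. The factor $e^{s\,\rd u(b)}$ replaces a gate $R$ by $e^{sq}Re^{-sq}$, where $q$ acts on its left site. This operator equals $R^{1/2}U(s)R^{1/2}$ with $U(s)=e^{sa}e^{-sa^*}$ and $a=R^{-1/2}qR^{1/2}$. Since $U'(0)$ is anti-self-adjoint, $\|U(s)\|\leq e^{Cs^2}$ for all real $s$. A single-edge insertion can likewise be moved to the middle of a gate, where its norm is at most $C$. H\"older's inequality for traces bounds the normalized partition function by the product of these norms. For the last claim we take $I=1$ and use~\eqref{eq:BK}.
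\end{proof}

\begin{lem}\label{lem:line}
For every $\omega\in\cG$ there is an equilibrium state $\mu$ such that the differences $h^i(x+1,0)-h^i(x-1,0)$, with $x$ odd, have the same joint law under $\mu$ as the operators $2(\rho^i_{x-1/2}+\rho^i_{x+1/2}-1)$ have under $\omega$.
\end{lem}
\begin{proof}
Let $X$ be a real local function of these operators. It commutes with $R_{\rm o}$. By Jensen's inequality and Lemma~\ref{lem:compare}, $e^{\ep\omega(X_n)}\leq C\|e^{\ep X_n}T_n\|/\|T_n\|$. The number $\|e^{\ep X_n}T_n\|^2$ is the spectral radius of $e^{2\ep X_n}T_n^2$. This is the transfer matrix of the classical model perturbed by the translates of $2\ep X$ along $2\bZ\times4\bZ$. Letting $n\to\infty$ and $\ep\searrow0$ gives $\omega(X)\leq\max_\mu\mu(X)$. The equilibrium states form a compact convex set, so the claim follows from the separation theorem.
\end{proof}

\section{Symmetries}\label{sec:sym}

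In this section we show that the flavor symmetry is unbroken.

The gates are invariant under permutations of the flavors, under the particle-hole map $\psi^i_j\mapsto(-1)^{j-1/2}\psi^{i*}_j$ of any single flavor, and under the group $SU(2)$ acting on flavors $1$ and $2$. Hence these maps preserve $\cG$. The local generators of $SU(2)$ are $S^a_j:=\frac12\sum_{i,k\leq2}\psi_j^{i*}(\sigma_a)_{ik}\psi^k_j$, so that $2S^3_j=q_j:=\rho_j^1-\rho_j^2$. For a finitely supported real function $\phi$ on the odd integers set $S^a(\phi):=\sum_x\phi(x)(S^a_{x-1/2}+S^a_{x+1/2})$. We call $O\in\fA$ a \emph{non-singlet} if its average over $SU(2)$ vanishes.

\begin{lem}\label{lem:mw}
Every ground state is $SU(2)$-invariant. If $O$ is a non-singlet, then $\omega(O^*\tau^xO)\to0$ as $|x|\to\infty$, uniformly in $\omega\in\cG$.
\end{lem}
\begin{proof}
Extend $\phi$ to a finitely supported function on the plaquettes of $2\bZ^2$ in the upper half-plane. The circulation of $\rd u$ around each plaquette vanishes. Summation by parts therefore writes $\sum_x\phi(x)(u(x+1,0)-u(x-1,0))$ as $(\xi,\rd u)$, where $\|\xi\|^2$ is the Dirichlet energy of the extension. Lemmas~\ref{lem:crude} and~\ref{lem:line}, applied to the $SU(2)$ rotations of $\omega$, give $\|S^a(\phi)\Omega\|\leq C\|\xi\|$ for all $a$. In two dimensions we can take $\phi=1$ on a given interval with $\|\xi\|$ arbitrarily small.

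The non-singlet $O^*$ can be written as $\sum_a[\sum_jS_j^a,O_a]$ with $O_a\in\fA$. Suppose that $\phi=1$ near the supports of the $O_a$ and $\phi=0$ near the support of some $O'\in\fA$. Then
\[
|\omega(O^*O')|=\big|\textstyle\sum_a\omega([S^a(\phi),O_aO'])\big|\leq C_O\|O'\|\,\|\xi\| .
\]
We take $O'=1$ and $O'=\tau^xO$.
\end{proof}

\section{Correctors and Gaussian domination}\label{sec:gd}

In this section we improve the constant of Lemma~\ref{lem:crude} for slowly varying test functions.

On the chain $(0,n)$ we set $u(x):=\sum_{0<j<x}q_j$ and $F:=\sum_{x\text{ odd}}u(x)$. If $O$ is neutral and supported in an interval, then $[u(x),O]$ is neutral, is supported in that interval, and vanishes unless $x$ belongs to it.

\begin{dfn}
A \emph{corrector} is a self-adjoint neutral non-singlet $\Phi\in\fA$. For even $x$ in the bulk of a long chain let $A_x:=B^{-1}(u(x+1)+\tau^x\Phi)B$. The operator $A_x-u(x)$ is local and neutral. So the commutators $[A_x^*,A_y]$ are local, translation covariant, and zero for large $|x-y|$. We regard them as elements of $\fA$ for all $x,y\in2\bZ$ and define
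\[
D_\Phi:=\re\sum_{x\in2\bZ}[A_0^*,A_x],\qquad
\kappa:=\max\Big\{0,\ \inf_\Phi\max_{\omega\in\cG}\omega(D_\Phi)\Big\}.
\]
\end{dfn}

\begin{thm}\label{thm:gd}
Let $k\geq1$ be an integer. For even $L$ let $\Delta=[0,kL]\times[0,L]$ and
\[
Y_\Delta:=\frac2L\sum_{x\in(0,kL)\text{ odd}}\big(u(x,L-1)-u(x,1)\big).
\]
Then $\log\|e^{sY_\Delta}\|_\Delta\leq k\kappa s^2/2+o(1)$ as $L\to\infty$, uniformly for $s$ in compact subsets of $\bR$.
\end{thm}
\begin{proof}
Fix a corrector and write $D=D_\Phi$ and $\kappa_\Phi=\max_\omega\omega(D)$. On the chain $(0,n)$ let $\Psi:=F+\Phi_n$ and $A:=B^{-1}\Psi B$. Then
\[
e^{\lambda\Psi}BB^*e^{-\lambda\Psi}=BUB^*,\qquad U:=e^{\lambda A}e^{-\lambda A^*},\qquad [A^*,A]=D_n+O(1).
\]
Each of $\Psi$, $A$ and $A^*$ is $F$ plus a sum of neutral terms of bounded range and norm. The derivation $[F,\cdot]$ is bounded on such terms and does not enlarge their ranges. Thus an $l$-fold commutator of a local neutral term with operators among $F,\Psi,A,A^*,D_n$ has norm at most $C^ll!$. In particular, all commutator series below converge for small $\lambda$, uniformly in $n$.

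For $Z:=e^{-\lambda^2D_n/4}Ue^{-\lambda^2D_n/4}$ we obtain
\[
(\partial_\lambda Z)Z^{-1}=A-A^*+\lambda[A^*,A]-\lambda D_n+O(\lambda^2n)=A-A^*+O(|\lambda|+\lambda^2n).
\]
Since $A-A^*$ is anti-self-adjoint, $\log\|Z\|\leq C+C|\lambda|^3n$. Lemma~\ref{lem:norm} now gives
\begin{equation}\label{eq:bulk}
\log\|BUB^*\|\leq\log\|Z\|+\log\|e^{\lambda^2D_n/4}T_ne^{\lambda^2D_n/4}\|\leq\log\|T_n\|+\tfrac{\lambda^2n}4(\kappa_\Phi+o(1)).
\end{equation}
The same expansion shows that $\log\|U\|$ and $\log\|e^{\lambda F}e^{-\lambda\Psi}e^{\lambda\Phi_n}\|$ are at most $C\lambda^2n$. The ground states of $BB^*$ are the shifts by $\tau$ of those of $T$, so they vanish on $\Phi$ by Lemma~\ref{lem:mw}. By Lemma~\ref{lem:norm},
\begin{equation}\label{eq:end}
\log\|e^{\lambda F}e^{-\lambda\Psi}B\|\leq C\lambda^2n+\log\|e^{-\lambda\Phi_n}B\|\leq\log\|B\|+o(|\lambda|)\,n .
\end{equation}

Take $\lambda=2s/L$ and $l=L/2-1$, and write
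\[
e^{\lambda F}(BB^*)^le^{-\lambda F}=e^{\lambda F}e^{-\lambda\Psi}(BUB^*)^le^{\lambda\Psi}e^{-\lambda F}.
\]
We use~\eqref{eq:bulk} for the $l-2$ inner factors. At the two ends we use~\eqref{eq:end} and the bound on $U$. This gives
\[
\limsup_{n\to\infty}\frac1n\log\frac{\|e^{\lambda F}(BB^*)^le^{-\lambda F}\|}{\|T_n\|^l}\leq\frac1L\Big(\frac{\kappa_\Phi s^2}2+o(1)\Big).
\]
The operator on the left is the transfer matrix from time $1$ to time $L-1$, with the reflections of $e^{sY_\Delta}$ inserted along a row of tiles. Closing the chain into a ring adds one gate to each even layer. These gates can be conjugated to the end of the product, so they change the norms by a factor independent of $n$. On the $n\times n$ torus we bound the trace by the norm times the dimension $2^{Nn}$, which is negligible. A row contains $n/(kL)$ tiles, and the claim follows by optimizing over $\Phi$.
\end{proof}

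\section{The constant $\kappa$ at weak coupling}\label{sec:weak}

In this section we test the variational problem with a corrector adapted to free fermions.

\begin{thm}\label{thm:weak}
As $\delta\to0$ we have $\kappa\leq2/\pi-(4/\pi^2-o(1))\,g$, uniformly over $\delta$-admissible $\nu$.
\end{thm}
\begin{proof}
\emph{The free model.} Take the pairs of sites of the odd gates as unit cells, and let $k$ be the momentum. For $\theta=\pi/4$ the operators $R_{\rm o}$ and $R_{\rm e}$ are, up to constants, the second quantizations of $\mathsf r_{\rm o}=\sqrt2+\sigma_1$ and $\mathsf r_{\rm e}=\sqrt2+\sigma_1\cos k+\sigma_2\sin k$. Let $\mathsf b:=\mathsf r_{\rm e}^{1/2}\mathsf r_{\rm o}^{1/2}$. Then
\[
\mathsf t:=\mathsf b^*\mathsf b=2+\cos k+\sqrt2(1+\cos k)\sigma_1+\sigma_2\sin k=e^{\epsilon\mathsf n},
\]
where
\[
\sinh\frac{\epsilon(k)}2=\cos\frac k2,\qquad
\mathsf n(k)=\frac{\sqrt2\,\sigma_1\cos(k/2)+\sigma_2\sin(k/2)}{(1+\cos^2(k/2))^{1/2}} .
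\]
Both functions are analytic and change sign under $k\mapsto k+2\pi$. We have $\mathsf n^2=1$, $\epsilon'(\pm\pi)=\mp1$, and $\epsilon''\leq0\leq\epsilon$ on $[-\pi,\pi]$.

Let $\omega_0$ be the quasi-free state in which each flavor fills the spectral subspace $\mathsf t>1$. In any free ground state, $\|\psi^*(f)\Omega\|\leq\|\mathsf t^{-l}f\|$ and $\|\psi(f)\Omega\|\leq\|\mathsf t^lf\|$ for all $l\geq0$. Hence $\omega_0$ is the only free ground state. By compactness, ground states converge to $\omega_0$ as $\delta\to0$, uniformly in $\nu$ and $\omega\in\cG$.

\emph{The corrector.} The self-adjoint operator $\mathsf y:=\ri\partial_k+\frac\ri2\mathsf n\mathsf n'$ commutes with $\mathsf n$. Write $\mathsf b=\mathsf w\mathsf t^{1/2}$, with $\mathsf w$ unitary, periodic and analytic. Let $\rd\Gamma_\pm$ be the sum and the difference of the second quantizations in flavors $1$ and $2$. Up to a multiple of $Q$, the operator $F$ is $\rd\Gamma_-$ of the sum of $\pm\ri\partial_k$ and a constant matrix. We can therefore choose a quadratic non-singlet $\Phi$ such that $F+\sum_x\tau^x\Phi$ becomes $\pm\rd\Gamma_-(\mathsf w\mathsf y\mathsf w^*)$. The sign does not affect $D_\Phi$.

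This $\Phi$ is not local, but its kernel decays exponentially. Its truncations are correctors, and their operators $D$ converge in norm. So we may compute with $\Phi$ itself. In the free model $\sum_xA_x$ is, up to the sign,
\[
A:=Y+\ri H,\qquad Y:=\rd\Gamma_-(\mathsf y),\qquad H:=\rd\Gamma_-(\epsilon'\mathsf n/2).
\]
Thus $[A^*,A]=\rd\Gamma_+(-\epsilon''\mathsf n)$. In every $\tau^2$-invariant state the expectation of this operator per cell is at most
\begin{equation}\label{eq:zeroth}
2\int_{-\pi}^\pi|\epsilon''(k)|\,\frac{\rd k}{2\pi}=\frac2\pi .
\end{equation}

\emph{The first order.} Let $R_x^0$ and $B_0$ denote the free operators. Taylor expansion of~\eqref{eq:gate} gives $R_x=R_x^0(1+gV_x+O(g\delta^2))$, where
\[
2V_x=\Big(\sum_iE^i_x\Big)^2+\sum_i(E^i_x-1),\qquad E^i_x:=\sqrt2K^i_x-1 .
\]
The interaction therefore changes $A$ by $\frac g2\sum_{x\in2\bZ}[A,\tau^x\mathcal V]$ to first order, where $\mathcal V:=V_1+B_0^{-1}V_0B_0$. By~\eqref{eq:zeroth}, translation invariance and the convergence of ground states,
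\begin{equation}\label{eq:first}
\max_{\omega\in\cG}\omega(D_\Phi)\leq\frac2\pi+g\re\omega_0([A^*,[A,\mathcal V]])+o(g).
\end{equation}
The state $\omega_0$ vanishes on commutators with $H$ and with $[Y,H]$. Hence the expectation in~\eqref{eq:first} equals $\omega_0([Y,[Y,\mathcal V]])=-\partial_\phi^2\omega_\phi(\mathcal V)|_{\phi=0}$, where $\omega_\phi:=\omega_0(e^{\ri\phi Y}\,\cdot\,e^{-\ri\phi Y})$.

In the state $\omega_\phi$ flavors $1$ and $2$ fill the band $\mathsf n(k)=1$ over the interval $(-\pi,\pi)$ shifted by $\phi$ in opposite directions. The covariance of $\omega_\phi$ is thus a function of $\mathsf t$ and the momentum. Both $\mathsf w$ and the shift by one site preserve the momentum and intertwine $\mathsf b^*\mathsf b$ with $\mathsf b\mathsf b^*$. Consequently, $\omega_\phi(\mathcal V)=2\omega_\phi(V_1)$.

On one cell, the covariance of a flavor shifted by $\phi$ is $\frac12(1+v(\phi)\cdot\sigma)$, where $v(\phi)\cdot\sigma=\int_{\phi-\pi}^{\phi+\pi}\mathsf n(k)\,\rd k/2\pi$. We find $v(0)=(1/\sqrt2,0,0)$ and $v'(0)=(0,1/\pi,0)$. For this flavor $K^i_1$ has mean $v_1$ and $(K^i_1)^2$ has mean $(1+|v|^2)/2$. So $E_1^i$ has mean $O(\phi^2)$, and $(E_1^i)^2+E_1^i-1$ has mean
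\[
|v|^2-\sqrt2v_1=|v(\phi)-v(0)|^2-\tfrac12 .
\]
Two flavors are shifted, so $\omega_\phi(V_1)=\omega_0(V_1)+\phi^2/\pi^2+O(\phi^3)$. The expectation in~\eqref{eq:first} equals $-4/\pi^2$.
\end{proof}

From now on $\delta$ is so small that $\kappa<2/\pi$.

\section{Scaling limit of the height function}\label{sec:limit}

In this section we show that certain scaling limits of $u$ are mixtures of Gaussian free fields. The argument is a Euclidean version of the Jost--Schroer theorem. Related uses of reflection positivity appear in~\cite{DKLM,OAb} for Gaussian limits, and in~\cite{Qi} for rotation invariance.

Let $\mu$ be an equilibrium state. Interpolate $u$ bilinearly from $2\bZ^2$ and set $u_\ell(z):=u(\ell z)$. Let $\dot H^{-1}$ be the real Hilbert space with the norm $\|f\|_{-1}^2=\langle f,(-\Delta)^{-1}f\rangle$. Writing $f$ as a divergence and using Lemma~\ref{lem:crude}, we get
\begin{equation}\label{eq:subg}
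\mu(e^{u_\ell(f)})\leq e^{C\|f\|_{-1}^2}.
\end{equation}
So $u_\ell(f)$ extends by continuity to all $f\in\dot H^{-1}$.

Fix a smooth probability density $\eta$ supported in $(0,1)$. Let $\eta_r$ be the measure $\eta(x-r)\,\rd x$ on the line $t=0$. Then $\|\eta_r-\eta_0\|_{-1}^2=\pi^{-1}\log r+O(1)$ as $r\to\infty$.

Choose $\log\ell$ uniformly in $[k,2k]$, independently of $u$. By~\eqref{eq:subg} and separability, along a sequence $k\to\infty$ the variables $u_\ell(f)$, $f\in\dot H^{-1}$, and $e^{2\pi\ri u_\ell(\eta_0)}$ converge jointly in law, together with their exponential moments. We denote the limits by $U(f)$ and $\zeta$. The field $U$ satisfies~\eqref{eq:subg}, and its law is invariant under translations and dilations. By Lemma~\ref{lem:rp} it is invariant and reflection positive with respect to all horizontal, vertical and diagonal lines. We call these lines \emph{mirrors}.

\begin{thm}\label{thm:gauss}
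There is a translation invariant function $\fK$ of $U$, with values in $[0,\kappa]$, such that conditionally on $\fK$ each $U(f)$ is centered Gaussian with variance $\fK\|f\|_{-1}^2$.
\end{thm}
\begin{proof}
\emph{Step 1: the covariance.} The spectral density of $U$ is $G(\alpha)/|p|^2$, where $\alpha$ is the polar angle of $p$ and $G$ is bounded. Let $c(t)$ be the Fourier transform of $y\mapsto G(\arctan y)/(1+y^2)$. Reflection positivity with respect to $t=0$ shows that $c(t+t')$ is a positive definite kernel on $(0,\infty)$. The function $c$ is even, continuous and vanishes at infinity. By the Bernstein--Widder theorem it is a mixture of the functions $e^{-v|t|}$, $v>0$. With $s=(1-v^2)/(1+v^2)$ this means that
\[
G(\alpha)=\int_{(-1,1)}\frac{\varrho(\rd s)}{1-s\cos2\alpha}
\]
for a finite measure $\varrho$.

The right side is holomorphic for $\re\alpha\notin\frac\pi2\bZ$. It is bounded where $\re\alpha$ has distance at least $\pi/8$ from $\frac\pi2\bZ$, since there $w=s\cos2\alpha$ satisfies $\re(w^2)\leq1/2$. The diagonal mirrors give the same statements with $\alpha$ shifted by $\pi/4$. So $G$ extends to a bounded entire function and is constant.

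Set $W(\varphi):=U(-\Delta\varphi)$ for $\nabla\varphi\in L^2$. Let $\varphi$ be a test function on one side of a mirror with reflection $\Theta$. Since $G$ is constant, $\bE[W(\varphi)W(\Theta\varphi)]=0$. The Cauchy--Schwarz inequality for the reflection positive form gives
\begin{equation}\label{eq:null}
\bE[W(\varphi)Z]=0
\end{equation}
for every square integrable $Z$ that depends only on the field on the other side.

\emph{Step 2: four points.} Consider points $z_1,\ldots,z_4$ with $z_1\notin\{z_2,z_3,z_4\}$. We claim that a mirror strictly separates one of them from the other three. It suffices to find an unrepeated vertex of their convex hull with exterior angle greater than $\pi/4$. If there are four distinct points, some vertex has exterior angle at least $\pi/2$. If there are three, two vertices do, and one of them is not repeated. If there are two, we take $z_1$.

By~\eqref{eq:null} and a partition of unity, $\bE[W(\varphi_1)\cdots W(\varphi_4)]=0$ if $\varphi_2,\varphi_3,\varphi_4$ vanish near the support of $\varphi_1$. It is enough that each of them be constant there. Indeed, there are test functions that equal one on a given compact set and have arbitrarily small Dirichlet energy.

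\emph{Step 3: the conditional covariance.} Let $\cF_+$ and $\cF_-$ be the $\sigma$-fields of the upper and lower half-planes. Let $[Z]$ be the class of $Z\in L^2(\cF_+)$ in the Hilbert space with squared norm $\bE[\overline{\Theta Z}Z]$. For test functions in the upper half-plane consider the symmetric bilinear map $v(\varphi,\varphi'):=[W(\varphi)W(\varphi')]$. Its norm is at most $C\|\nabla\varphi\|_2\|\nabla\varphi'\|_2$. By Step~2 it vanishes if $\varphi'$ is constant near the support of $\varphi$. We claim that
\begin{equation}\label{eq:local}
v(\varphi,\varphi')=\sum_{i,j}\int a_{ij}\,\partial_i\varphi\,\partial_j\varphi'
\end{equation}
with unique bounded vector-valued functions $a_{ij}=a_{ji}$.

To prove this, note that the kernel of each component of $v$ is supported on the diagonal. So the component is locally a finite sum $\sum_\alpha c_\alpha(\varphi\,\partial^\alpha\varphi')$ with distributions $c_\alpha$. Multiply $\varphi$ and $\varphi'$ by $e^{-\ri p\cdot z}$ and $e^{\ri p\cdot z}$ and let $|p|\to\infty$. The bound on $v$ shows that only $|\alpha|\leq2$ occurs and that the top coefficients are bounded functions. After subtracting the corresponding term~\eqref{eq:local}, a symmetric form of order at most one remains. Its first-order part vanishes by symmetry, and its zeroth-order part vanishes on taking $\varphi'$ locally constant.

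Horizontal translations and dilations act unitarily on the Hilbert space, so the norm of $a_{ij}$ is constant. Upward translations form a self-adjoint contraction semigroup. A vector whose norm they preserve is fixed by them, so $a_{ij}$ does not depend on $t$. The scalar product of its values at $x$ and $x'$ is a continuous and dilation invariant function of $x-x'$. Hence $a_{ij}$ is constant.

Let $\cI$ be the translation invariant $\sigma$-field. Up to null sets it is contained in both $\cF_+$ and $\cF_-$. Averaging over translations within the half-plane, we obtain from the mean ergodic theorem
\begin{equation}\label{eq:cond}
\bE[W(\varphi)W(\varphi')\,|\,\cF_-]=\bE[W(\varphi)W(\varphi')\,|\,\cI]=\int\nabla\varphi\cdot\mathbf a\nabla\varphi'
\end{equation}
with an $\cI$-measurable symmetric matrix $\mathbf a$. The second equality extends to all $\varphi,\varphi'$ by translation invariance and density. By~\eqref{eq:null} both of its sides vanish if $\varphi$ is supported in the upper half-plane and $\varphi'$ is harmonic there. This forces $\mathbf a$ to be a scalar, which we call $\fK$.

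\emph{Step 4: the law.} Given $\varphi$, let $\varphi_s$ be its orthogonal projection, in the Dirichlet norm, onto the functions harmonic in $t>s$. It depends continuously on $s$ and interpolates between $0$ and $\varphi$. By~\eqref{eq:null} and~\eqref{eq:cond}, $W(\varphi_s)$ and $W(\varphi_s)^2-\fK\|\nabla\varphi_s\|_2^2$ are martingales for the filtration of the half-planes $t<s$. By~\eqref{eq:subg} and Kolmogorov's criterion they are continuous in the time $\|\nabla\varphi_s\|_2^2$. L\'evy's characterization of Brownian motion gives the conditional law.

Finally, let $f$ be the difference of the length measures on $[0,k]\times\{1\}$ and $[0,k]\times\{0\}$. Apply~\eqref{eq:BK} and Theorem~\ref{thm:gd} to the translate of $\mu$ by $(1,1)$. Together with~\eqref{eq:subg} this gives $\bE e^{s^2\fK\|f\|_{-1}^2/2}=\bE e^{sU(f)}\leq e^{k\kappa s^2/2}$. Let $s\to\infty$ and then $k\to\infty$. Since $\|f\|_{-1}^2/k\to1$, we get $\fK\leq\kappa$.
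\end{proof}

\section{Vanishing of $\kappa$}\label{sec:zero}

In this section the non-abelian symmetry is used in an essential way. The first lemma combines twist operators~\cite{LSM} with the complex rotations of~\cite{MS,KT}.

Define weights $\eta^\ell(y)\geq0$, $y\in2\bZ$, by $u_\ell(\eta_0)=\sum_y\eta^\ell(y)u(y,0)$. They are $O(1/\ell)$ and sum to one. For even $x$ set $\bar u_x:=\sum_y\eta^\ell(y)u(x+y)$. Since $u(x)$ has integer spectrum, $e^{2\pi\ri\bar u_x}$ is a local operator.

\begin{lem}\label{lem:pin}
For every $\omega\in\cG$ we have $\liminf_{\ell\to\infty}\|(e^{2\pi\ri\bar u_0}-1)\Omega\|=0$.
\end{lem}
\begin{proof}
Take $\mu$ from Lemma~\ref{lem:line} and $(U,\zeta)$ as in Sec.~\ref{sec:limit}. It suffices to prove that $\zeta=1$ almost surely. Fix $\kappa'\in(\kappa,2/\pi)$. We estimate in two ways the number
\[
\Xi(r):=\lim\bE\big[\sin(\pi u_\ell(\eta_0))\sin(\pi u_\ell(\eta_r))\big]=\tfrac12\re\bE\big[e^{\ri\pi U(\eta_r-\eta_0)}(1-\zeta)\big].
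\]

\emph{Lower bound.} Let $Z:=\bE[\zeta\,|\,U]$ and let $Z_r$ be its translate by $(r,0)$. By stationarity $Z_r=Ze^{2\pi\ri U(\eta_r-\eta_0)}$. Hence
\[
\bE[|Z|^2;\fK>0]=\bE\big[\bar ZZ_re^{-2\pi\ri U(\eta_r-\eta_0)};\fK>0\big].
\]
Approximate $Z$ in $L^2$ by linear combinations of the variables $e^{\ri U(f)}$. Since $\|\eta_r-\eta_0\|_{-1}\to\infty$, Theorem~\ref{thm:gauss} shows that the right side tends to zero as $r\to\infty$. So $Z=0$ on $\{\fK>0\}$. On $\{\fK=0\}$ we have $U=0$. Therefore, for some $c>0$ and all large $r$,
\begin{equation}\label{eq:lower}
\Xi(r)\geq c\,\mathbb P(\fK>0)\,r^{-\pi\kappa'/2}+\tfrac12\bE[1-\re\zeta;\fK=0].
\end{equation}

\emph{Upper bound.} For fixed $\ell$ the expectation of the product of sines equals $\omega(O\Sigma O')$. Here $O=\sin(2\pi S^3(f))$ and $O'=\sin(2\pi S^3(f'))$, with $f$ and $f'$ supported within bounded distance of $[0,\ell]$ and $[r\ell,(r+1)\ell]$. The operator $\Sigma$ is the product of $(-1)^{q_j}=(-1)^{\rho_j^1+\rho^2_j}$ over an interval, so it commutes with every $S^a_j$.

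By Lemma~\ref{lem:mw} we may replace $S^3$ by $S^1$ in $O$ and $O'$. Then $O$ changes sign under the rotation by $\pi$ about the third axis. Thus $O=\sum_{l\text{ odd}}O_l$, where $[\sum_jS^3_j,O_l]=lO_l$ and $\|O_l\|\leq1$. Let $\phi$ equal $\Lambda\geq1$ near the support of $O$ and zero near the support of $O'$. Conjugation by $e^{\pm S^3(\phi)}$ multiplies $O_l\Sigma O'$ by $e^{\pm l\Lambda}$. It follows that
\begin{equation}\label{eq:ms}
|\omega(O\Sigma O')|\leq Ce^{-\Lambda}\,\omega(e^{2S^3(\phi)})^{1/2}\,\omega(e^{-2S^3(\phi)})^{1/2}.
\end{equation}

Let $\chi(z)$ equal one for $|z|\leq2$, vanish for $|z|\geq r/2$, and be affine in $\log|z|$ in between. The function $\frac\Lambda2(1+\chi(z)-\chi(z-(r,0)))$ has Dirichlet energy $\pi\Lambda^2/\log(r/4)$. Cut it off near infinity at an additional cost of at most one, and call its restriction to the horizontal axis $\varphi$. For the measure $\varphi'(x)\,\rd x$ on this axis, the squared norm in $\dot H^{-1}$ is a quarter of the minimal Dirichlet energy of an extension of $\varphi$ to the plane.

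Let $\phi(x)$ be the average of $\varphi(\cdot/\ell)$ over $[x-1,x+1]$. Then $2S^3(\phi)$ corresponds to $-u_\ell(\varphi'\,\rd x)$. We average~\eqref{eq:ms} over $\ell$ and use Theorem~\ref{thm:gauss} to obtain
\[
\Xi(r)\leq C\exp\Big(-\Lambda+\frac{\pi\kappa'\Lambda^2}{8\log(r/4)}\Big).
\]
The choice $\Lambda=4\log(r/4)/(\pi\kappa')$ gives $\Xi(r)\leq Cr^{-2/(\pi\kappa')}$. Since $\pi\kappa'/2<1$, both terms on the right side of~\eqref{eq:lower} must vanish.
\end{proof}

\begin{thm}\label{thm:zero}
We have $\kappa=0$.
\end{thm}
\begin{proof}
For $\omega\in\cG$ the quadratic function $\Phi\mapsto\omega(D_\Phi)$ is convex. Indeed, $A=B^{-1}\Phi_nB$ satisfies $A^*=\beta(A)$, so $\omega([A^*,A])=\|A\Omega\|^2-\|\hat TA\Omega\|^2\geq0$. The same expression is affine and continuous on the compact convex set $\cG$. The minimax theorem~\cite{Fa} therefore allows us to exchange the infimum and the maximum in the definition of $\kappa$. It remains to prove that $\inf_\Phi\omega(D_\Phi)\leq0$ for each fixed $\omega$.

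Let $P(s):=s-(2\pi)^{-1}\sin2\pi s$ and $\Phi:=P(\bar u_0)-u(1)$. This is a local odd function of the $q_j$, and hence a corrector. We have $B^{-1}u(y)B=u(y)+\tau^yb$ for even $y$, with a neutral non-singlet $b\in\fA$. Thus
\[
A_x=P(a_x),\qquad a_x:=\bar u_x+\bar b_x,\qquad \bar b_x:=\textstyle\sum_y\eta^\ell(y)\tau^{x+y}b .
\]
The exponentials $e^{\ri sa_x}$ with $|s|\leq2\pi$ are bounded uniformly in $\ell$. Commutators of two operators among the $\bar u_x,\bar b_x,\bar b_x^*$ are $O(\ell^{-1})$, and double commutators are $O(\ell^{-2})$. Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
e^{\ri sa_x}=e^{\ri s\bar u_x}e^{\ri s\bar b_x}+O(\ell^{-1}),\qquad
[A_0^*,A_x]=[a_0^*,a_x]\,P'(a_0^*)P'(a_x)+O(\ell^{-2}).
\end{equation}
Only $O(\ell)$ values of $x$ contribute to $D_\Phi$, so $|\omega(D_\Phi)|\leq C\|P'(a_0)\Omega\|+C/\ell$. By Lemma~\ref{lem:mw}, $\|\bar b_0\Omega\|\to0$. Since $P'(s)=1-\cos2\pi s$, Lemma~\ref{lem:pin} and~\eqref{eq:duhamel} show that $\|P'(a_0)\Omega\|\to0$ along a sequence of values of $\ell$.
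\end{proof}

\section{Peierls bound for level lines}\label{sec:loops}

In this section we show that long level lines of $u$ are exponentially rare. The loop representation is of the type used in~\cite{BKW,Ke}.

Orient the edges with $q_e=1$ upwards and those with $q_e=-1$ downwards. A vertex meets zero, two or four oriented edges, and half of them point towards it. If there are four, we split them into two consistently oriented pairs. Joining the two left edges and the two right edges has weight $\cos^2\theta$. Joining the two lower edges and the two upper edges has weight $\sin^2\theta$. The weights of the allowed splittings add up to the weight of flavors $1$ and $2$ at the vertex, which is $\cos^2\theta$, $\sin^2\theta$ or $1$.

We have thus extended each configuration by splittings that are conditionally independent given the configuration. The oriented edges now form non-crossing lines. Reversing a piece of a line means exchanging flavors $1$ and $2$ along it, and this preserves the weight of every vertex it passes through.

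Let $L\geq16$ be a power of two and tile the plane by \emph{cells} of side $L/4$. A cell is \emph{bad} if it meets a line whose diameter in the maximum norm is at least $L$.

\begin{lem}\label{lem:peierls}
For every $\ep>0$ there exists $L$ such that any $k$ given cells are all bad with probability at most $\ep^k$. This holds in every equilibrium state and on all sufficiently large tori with factorial side.
\end{lem}
\begin{proof}
Let $\Delta$ be the square of side $L$ concentric with a cell. If the cell is bad, then a piece of a line runs from an edge $e$ in the cell to a first edge $e'$ at maximum distance $L/4$ from $e$. This piece stays inside $\Delta$. Let $X$ be the conditional probability, given the configuration, that such a piece exists. The squares $\Delta$ fall into $16$ tilings. By the chessboard estimate,~\eqref{eq:multi} and~\eqref{eq:BK}, it suffices to prove that $\|X\|_\Delta\to0$ as $L\to\infty$.

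At the cost of a factor $2L^4$ we fix $e$, $e'$ and the orientation of $e$. In every tile of the torus we reverse the piece between the midpoints of the two edges. This map is injective and preserves weights. It remains to bound $\|I\|_\Delta$, where the insertion $I\geq0$ requires that the halves of $e$ have prescribed opposite orientations and that the halves of $e'$ have opposite orientations.

Let $\bL=(1,1)+2\bZ^2$. In the presence of $I$ the circulation of $\rd u$ around the plaquette containing $e$ is $\pm2$, with a known sign. For $\Lambda\geq1$ and $r_0$ much larger than $\Lambda$ define
\[
\chi(z):=\Lambda\max\Big\{0,\ \log\frac{L}{8\max\{|z-e|,r_0\}}\Big\}.
\]
Multiply the circulation around each plaquette by the value of $\chi$ at its center, and sum by parts. This gives
\[
I=(L/8r_0)^{-2\Lambda}\,I\,e^{(\xi,\rd u)},
\]
where $\xi$ is, up to a sign, the rotated discrete gradient of $\chi$.

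Consider the maximal dyadic squares $\square$ whose side $L_\square$ is at most $\operatorname{dist}(\square,e)/\Lambda$. Keep those contained in the annulus $r_0\leq|z-e|\leq L/8$. There are at most $C\Lambda^2\log L$ of them. On the bonds inside each $\square$ replace the vertical and horizontal components of $\xi$ by their values at one such bond. These values are $O(1/L_\square)$, and the error at distance $r$ from $e$ is $O(1/r)$, uniformly in $\Lambda$.

We obtain $\xi=\xi_1+\xi_2+\xi_3$, where $\xi_1$ and $\xi_2$ are the vertical and horizontal piecewise constant parts. The bonds that cross the boundaries of the squares, or lie near the boundary of the annulus, contribute to $\|\xi_3\|^2$ an amount bounded in $L$. So $\|\xi_3\|^2\leq C\log L+C_{\Lambda,r_0}$. By H\"older's inequality,
\[
\|I\|_\Delta\leq(L/8r_0)^{-2\Lambda}\prod_{i=1}^3\|Ie^{3(\xi_i,\rd u)}\|_\Delta^{1/3}.
\]
We bound the third factor by Lemma~\ref{lem:crude}. For the first two we use~\eqref{eq:multi}, placing $e$ and $e'$ in squares of side $2$. Each $\square$ carries $e^{sY_\square}$, or its rotation, with $|s|\leq C$. By Theorems~\ref{thm:gd} and~\ref{thm:zero} we can choose $r_0$ so that each of these insertions has seminorm at most $e^{1/\Lambda^2}$. Altogether $\|X\|_\Delta\leq C_\Lambda L^{C-2\Lambda}$, with $C$ independent of $\Lambda$. We take $\Lambda$ large.
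\end{proof}

\section{Mass gap and chiral symmetry breaking}\label{sec:final}

In this section we deduce Theorem~\ref{thm:main} from the Peierls bound.

\begin{thm}\label{thm:gap}
Item~(A) of Theorem~\ref{thm:main} holds.
\end{thm}
\begin{proof}
Take $\ep$ small in Lemma~\ref{lem:peierls} and set $M:=L^{-2}$. On the $n\times n$ torus the lines that wind in the time direction contain at least $n|Q|$ edges. They are covered by disjoint connected sets of bad cells, each containing at least $n/L$ cells. The number of connected sets of $k$ cells is at most $n^2C^k$, with an absolute constant $C$. Summing over families of such sets gives
\[
\bE e^{Mn|Q|/2}\leq\exp\Big(n^2\sum_{k\geq n/L}(Ce\ep)^k\Big)\leq2
\]
for large factorial $n$. A trace of a positive operator lies between its norm and $2^{Nn}$ times its norm. Opening the ring changes the transfer matrix, as a positive operator, by at most a constant factor. We conclude that
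\begin{equation}\label{eq:chem}
\|e^{\pm MQ}T_n\|\leq C\|T_n\| .
\end{equation}

Let $O$ be as in the theorem. Using permutations of the flavors and particle-hole maps, we may assume that $q:=q_1-q_2\geq1$. The neutral operator $X:=e^{Mq}\re(O^*\beta(O))-O^*O$ has non-positive expectation in every ground state of $e^{MQ}T$. By Lemma~\ref{lem:norm} and~\eqref{eq:chem}, as $n\to\infty$ and then $s\searrow0$,
\[
\|e^{sX_n}T_n\|^2=\|T_ne^{2sX_n}T_n\|\leq\|e^{-MQ}T_n\|\,\|e^{2sX_n}e^{MQ}T_n\|\leq C\|T_n\|^2e^{sn\,o(1)}.
\]
Jensen's inequality and Lemma~\ref{lem:compare} give $\omega(X)\leq0$ for all $\omega\in\cG$. The vectors $O\Omega$ with given charges span a subspace invariant under $\hat T$, and we have shown that $\hat T\leq e^{-M}$ on it.
\end{proof}

Write $\psi^i_j=\ri^{j-1/2}(c^{2i-1}_j+\ri c^{2i}_j)/2$ with Majorana operators $c^a_j$, and set $\mathsf e^a_x:=\ri c^a_{x-1/2}c^a_{x+1/2}$. Then $K_x=\frac12\sum_{a=1}^{2N}\mathsf e^a_x$. Let $\mathfrak E$ be the algebra of polynomials in the $\mathsf e^a_x$ with real coefficients. It contains every real even local function of the operators $2\rho^1_j-1=\ri c^1_jc^2_j$.

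\begin{thm}\label{thm:ssb}
If $\omega\in\cG$, then $\omega\circ\gamma\in\cG$. There exist $\omega\in\cG$ and a self-adjoint $X\in\mathfrak E$ such that $\omega(\gamma(X))\neq\omega(X)$.
\end{thm}
\begin{proof}
We have $\gamma\beta=\beta\gamma$ and $\gamma(O^*)=\beta^{-1}(\gamma(O)^*)$. Hence $\omega\circ\gamma(O^*\beta^k(O))=\langle\gamma(O)\Omega,\hat T^{k+1}\gamma(O)\Omega\rangle$, which proves the first claim.

Fix $\omega\in\cG$ and take $\mu$ from Lemma~\ref{lem:line}. By Lemma~\ref{lem:peierls} all lines are finite loops, and the number of loops surrounding a face has finite mean. Up to a constant, $u$ is the signed number of surrounding loops, which is a stationary integrable field. By the ergodic theorem $\bar u_0-u(0)$ converges in probability as $\ell\to\infty$, and $\bar u_2-\bar u_0\to0$. By Lemma~\ref{lem:pin} the limit is an integer. The particle-hole map of flavor $2$ gives the same statements for $(h^1+h^2)/2$, and therefore they hold for $h^1$. So the functions
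\[
X^\ell:=\cos\Big(\pi\sum_y\eta^\ell(y)\big(h^1(y,0)-h^1(0,0)\big)\Big)
\]
converge in $L^1(\mu)$ to a $\tau^2$-invariant variable with values $\pm1$. We regard $X^\ell$ as an element of $\mathfrak E$.

For large $\ell$, any average of even translates of $X^\ell$ has modulus at least $1/2$ with probability at least $1/2$. Thus $\|e^{\pm\ep X^\ell_n}\Omega\|\geq c_\ell\,e^{\ep n/4}$ for one of the signs, when $\ep\in(0,1)$. By Lemmas~\ref{lem:compare} and~\ref{lem:norm} there is $\omega_\ell\in\cG$ with $|\omega_\ell(X^\ell)|\geq1/2$.

On a finite chain the operator $h(x):=\sum_{0<j<x}(2\rho^1_j-1)$ has the parity of $x$. Therefore $\tau^xX^\ell=(-1)^x\cos(\pi\sum_y\eta^\ell(y)h(x+y))$ for all $x$ in the bulk. Moreover, $B^{-1}h(y+1)B=h(y)+\tau^yb$ for even $y$, where $b$ is the sum of a non-singlet and the particle-hole image of a non-singlet. Lemma~\ref{lem:mw} and the first estimate in~\eqref{eq:duhamel} show that $\omega'(\gamma(X^\ell)+X^\ell)\to0$ uniformly in $\omega'\in\cG$. We take $\omega'=\omega_\ell$ with $\ell$ large.
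\end{proof}

\begin{thm}\label{thm:condensate}
Item~(C) of Theorem~\ref{thm:main} holds if $\delta$ is small enough.
\end{thm}
\begin{proof}
Place a spin $s_x\in\{\pm1\}^{2N}$ at each odd $x\in(0,n)$. Represent $\mathsf e^a_x$ by the flip of $s^a_x$ for odd $x$, and by multiplication by $s^a_{x-1}s^a_{x+1}$ for even $x$. This is a faithful representation of the algebra generated by the $\mathsf e^a_x$. It turns $T_n(m)$ into the transfer matrix of a nearest-neighbor spin model with the positive bond weights
\[
\int\alpha^{2N}\prod_a\big(1+y\,1_{\{s^a_z=s^a_{z'}\}}\big)\,\nu(\rd\theta).
\]
Here $y=e^{J+m}-1$ on horizontal bonds and $y=\coth\frac{J-m}2-1$ on vertical bonds. For each direction $\alpha$ is a smooth positive function of $(\theta,m)$. For $m=0$ this is the model of Remark~\ref{rem:AT}, up to a constant factor.

\emph{Gibbs states differ.} Let $X$ be as in Theorem~\ref{thm:ssb}. Let $\tilde X$ be the ratio of the kernels of $R_{\rm o}^{1/2}XR_{\rm o}^{1/2}$ and $R_{\rm o}$. It is a real local function of two rows of spins, even in each color. Apply Lemma~\ref{lem:compare} to the product of sparse periodic translates of $(1\pm\ep X)^{1/2}$. As in the proof of Lemma~\ref{lem:line}, we find that $\omega(X)$ lies between the smallest and the largest expectation of $\tilde X$ in periodic Gibbs states, for every $\omega\in\cG$. By Theorem~\ref{thm:ssb} two periodic Gibbs states differ on $\tilde X$.

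\emph{The pressure has a corner.} We use the standard random-cluster argument~\cite[Ch.~4]{Gr}. Expanding the product over $a$ couples the spins to bond variables $\xi_b\in\{0,1\}^{2N}$. Their weight is $\prod_bw_m(|\xi_b|)\prod_a2^{k(\xi^a)}$, where $w_m(l):=\int\alpha^{2N}y^l\,\rd\nu$ and $k(\xi^a)$ counts the clusters of color $a$. The function $w_m$ is log-convex, so the FKG lattice condition holds.

Fixing boundary spins amounts to conditioning the wired measure on a decreasing event. Hence in every Gibbs state the law of $\xi$ is stochastically dominated by the infinite volume wired measure, which is its law in the plus state. Since $\partial_m\log y>0$, the function $\partial_m\log w_m(l)|_{m=0}$ is strictly increasing in $l\in\{0,\ldots,2N\}$ if $\delta$ is small.

Suppose that $p$ is differentiable at $0$. Then the mean of $\partial_m\log w_m(|\xi_b|)$ per unit area is the same in all periodic Gibbs states. Strict monotonicity and domination force $\xi$ to have the wired law in all of them. By the Burton--Keane theorem each color has at most one infinite cluster. Given $\xi$, the spins of the finite clusters are independent and uniform. So all periodic Gibbs states agree on functions that are even in each color, which is a contradiction.

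By the variational principle the one-sided derivatives of $p$ exist and $p'(0+)\geq p'(0-)$. They differ and $p$ is even, so $p'(0+)>0$.
\end{proof}

\end{document}
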